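# The sharp large-deviation rate for the rank of a random matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ matrix with independent real entries, none of which has an atom of mass greater than $b<1$. We prove that $\mathbb P(\operatorname{rank}A\le n-k)\le (b+o(1))^{nk}$, uniformly for $1\le k\le n$. The base $b$ is optimal for every $k$. In particular, a random sign matrix has corank at least $k$ with probability $(1/2+o(1))^{nk}$ for all $1\le k<n$. This confirms a conjecture previously known only for $k\le c\sqrt{\log n}$.

## 1. Introduction

Let $M_n$ be a uniformly random $n\times n$ matrix with entries $\pm1$. With probability $2^{-nk}$ its first $k+1$ rows coincide, and then its rank is at most $n-k$. It has been conjectured that this gives the correct rate:
$$
\mathbb P(\operatorname{rank}M_n\le n-k)=(1/2+o(1))^{nk}.\tag{1}
$$
Hunter, Kwan, Sauermann and Sawhney state the conjecture for all $k$ in [HKSS, §1.1]. Song and Wang [SW] attribute it to Vu.

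**Known sharp results.** The case $k=1$ is Tikhomirov's theorem [T], which followed [KKS, TV, BVW]. Finer singularity asymptotics for i.i.d. finitely supported entries are in [JSS1, HSW]. Jain, Sah and Sawhney [JSS2] obtained the sharp rate for Bernoulli matrices and fixed $k$. Song and Wang [SW] extended this to $k\le c\sqrt{\log n}$, the largest range we know of.

**Known results with an unspecified rate.** Rudelson [R] proved the bound $e^{-cnk}$ for i.i.d. subgaussian entries and $k\le c\sqrt n$. It was proved for sign matrices and all $k$ in [HKSS]. Polavarapu [P] extended it to independent entries satisfying only
$$
\sup_{x\in\mathbb R}\mathbb P(A_{ij}=x)\le b<1\qquad\text{for all }i,j.\tag{2}
$$
A symmetric analogue is in [LYY]. For $k=1$ under (2), Bourgain, Vu and Wood [BVW] proved the bound $(\sqrt b+o(1))^n$ for entries in a fixed finite set. Hunter, Kwan and Sauermann [HKS] proved $\sup_z\mathbb P(\det A=z)\le e^{-cn}$ under (2) alone.

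We obtain the optimal rate for every $k$, assuming only (2).

**Theorem 1.1.** *For all $b\in(0,1)$ and $\varepsilon>0$ there is $n_0$ with the following property. If $n\ge n_0$ and $A$ is an $n\times n$ matrix with independent real entries satisfying (2), then*
$$
\mathbb P(\operatorname{rank}A\le n-k)\le(b+\varepsilon)^{nk}\qquad\text{for all }1\le k\le n.
$$
*Moreover, $\sup_z\mathbb P(\det A=z)\le(b+\varepsilon)^n$.*

To our knowledge this is new even for $k=1$, where it removes the square root from the bound of [BVW].

**Corollary 1.2.** *Let the entries of $A$ be independent copies of a fixed random variable $\xi$ whose largest atom has mass $b\in(0,1)$. Then*
$$\mathbb P(\operatorname{rank}A\le n-k)=(b+o(1))^{nk}$$
*in each of the following cases:*

1. *$\xi$ is a uniform sign, uniformly for $1\le k<n$. Thus (1) holds.*
2. *$\mathbb P(\xi=0)=b$, uniformly for $1\le k\le n$.*
3. *$\xi$ is arbitrary, $k<n$ and $k\to\infty$.*

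*Proof.* The upper bound is Theorem 1.1. The lower bounds come, respectively, from $k+1$ equal rows, from $k$ zero rows, and from $k+1$ rows filled with the most likely value. ∎

### Outline

The two ranges $k\le\alpha n$ and $k>\alpha n$, with $\alpha$ a small constant, need different arguments. In both we construct a small deterministic family of subspaces such that the row space contains, or nearly contains, one of them.

For $k\le\alpha n$ (Sections 3 and 4), we build the subspace one coordinate at a time. An entropy inequality shows that nearly every step adds exactly one dimension. A Fourier argument shows that most steps have unusually few possible outcomes. This rules out structured kernels up to probability $e^{-Mnk}$, for any fixed $M$. The lack of an estimate of this strength is the obstacle identified in [SW, §1.1].

For $k>\alpha n$ (Sections 5 and 6), we use the geometry of numbers. The main step is Theorem 5.3: up to changing $o(N)$ dimensions, only $e^{o(N^2)}$ subspaces are spanned by sublattices of $\mathbb Z^N$ of determinant at most $(\log N)^{O(N)}$.

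Several ideas come from earlier work.

- Lemma 2.2 is a form of the counting argument of [KKS].
- The two cases in Section 4 parallel the unexceptional and exceptional spaces of [TV].
- The backward trajectory and the $\ell^2$ decrement in Section 4 are adapted from [T].
- Lemma 3.3 combines a Bohr-set argument as in [TV] with the pigeonholing into boxes of [HKSS].
- The extremal sublattices in Section 5 come from the canonical filtration of Harder–Narasimhan, Stuhler and Grayson; see [RS].

The only deep result we quote is the reverse Minkowski theorem [RS]. No earlier singularity estimate is used.

## 2. Preliminaries

Logarithms are natural. A *flat* is a nonempty affine subspace, and its *direction* is the parallel linear subspace. For $S\subseteq[n]$, we write $\mathbb R^S$ for the coordinate subspace of $\mathbb R^n$ and $x_S$ for the projection of $x$ onto it. We identify $\mathbb R^t$ with $\mathbb R^{[t]}$.

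### Reduction to finite supports

By increasing $b$ slightly and decreasing $\varepsilon$, we may assume that $b$ is rational. Fix a positive integer $q$ with $bq\in\mathbb Z$.

Call a random variable *admissible* if it is a uniformly random term of a list of $q$ real numbers in which no number occurs more than $bq$ times. It then takes between $2$ and $q$ values, each with probability in $[1/q,b]$. A random vector or matrix is admissible if its entries are independent and admissible.

An entry satisfying (2) can be realized as $F^{-1}((\omega+J)/q)$. Here $F^{-1}$ is its quantile function, and $\omega$ and $J$ are independent and uniform on $(0,1)$ and $\{0,\dots,q-1\}$. Each level set of $F^{-1}$ is an interval of length at most $b$. Hence, for all but countably many values of $\omega$, the entry is admissible conditionally on $\omega$.

Realize all entries independently in this way and condition on the variables $\omega$. It then suffices to prove Theorem 1.1 uniformly for admissible matrices. **From now on $A$ is admissible**, with rows $R_1,\dots,R_n$.

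### Two elementary bounds

**Lemma 2.1** (Odlyzko [O]). *If $X$ is an admissible vector and $W$ is a flat of codimension $c$, then $\mathbb P(X\in W)\le b^c$.*

*Proof.* On $W$, some $c$ coordinates are determined by the others. Condition on the others. ∎

For a deterministic subspace $V\subseteq\mathbb R^n$, put
$$
\rho(V)=\max_{j\in[n]}\ \max_{a\in\mathbb R^n}\mathbb P(R_j\in a+V).
$$
This function is increasing in $V$ and takes finitely many values, all in $[q^{-n},1]$.

**Lemma 2.2.** *Let $V=\operatorname{span}(R_1,\dots,R_{n'})$, where $n'\le n$. For a fixed subspace $U$, an integer $h\ge0$ and $\sigma>0$,*
$$
\mathbb P\big(\dim(V+U)-\dim U\le n'-h,\ \ \rho(V+U)\le\sigma\big)\le\binom{n'}h\sigma^h.
$$

*Proof.* On this event, some $n'-h$ rows together with $U$ span $V+U$. Choose their indices and condition on these rows. The other $h$ rows must all lie in a subspace that is now fixed and has $\rho\le\sigma$. ∎

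## 3. Three lemmas

### Stable flats

Let $\mu$ be a finitely supported probability measure on $\mathbb R^n$. Call a flat $W$ *stable* if $\mu(W)>0$ and
$$
\mu(W')\le e^{-(\dim W-\dim W')/n}\mu(W)\quad\text{for every flat }W'\subseteq W.
$$
A stable flat is the affine hull of the support points it contains.

**Lemma 3.1.** *Every flat $F$ with $\mu(F)>0$ contains a stable flat of mass at least $\mu(F)/e$. There are at most $e^{2n}\tau^{-(u+1)}$ stable flats of dimension $u$ and mass at least $\tau$.*

*Proof.* For the first claim, take a flat $W\subseteq F$ maximizing $\mu(W)e^{-\dim W/n}$.

For the second, draw $u+1$ independent samples from $\mu$. By stability, their affine hull equals any given flat of the stated kind with probability at least
$$
\tau^{u+1}\prod_{j=1}^u(1-e^{-j/n})\ge\tau^{u+1}\prod_{j=1}^n\frac j{2n}\ge\tau^{u+1}e^{-2n}.
$$
These events are disjoint for distinct flats. ∎

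### Fixing a few coordinates

If a flat has large codimension, its probability can be greatly increased by fixing a small fraction of the coordinates. We state this in contrapositive form.

**Lemma 3.2.** *Let $0<\delta<1/2$ and $K\ge1$, and let $n$ be large in terms of $q$ and $\delta$. Let $X$ be admissible in $\mathbb R^s$, with $s\le n$. Let $W\subseteq\mathbb R^s$ be a flat of codimension $c$ with $\mathbb P(X\in W)>0$. Suppose that*
$$
\mathbb P(X\in W\mid X_T=x_T)\le K\,\mathbb P(X\in W)
$$
*whenever $|T|\le2\delta n$ and $x\in\operatorname{supp}X$. Then $c\le32q^2\delta^{-2}(1+\log K)$.*

*Proof.* After an affine change in each coordinate, we may assume that each $X_i$ has minimum $0$ and maximum $1$. Let $Y$ have the law of $X$ conditioned on $X\in W$, and let $D(T)=\mathrm{KL}(Y_T\|X_T)$ be the relative entropy.

By Bayes' rule, $D(T)\le\log K$ when $|T|\le2\delta n$. For every $T$ we have $D(T)\le n\log q$. Let $T_p$ contain each element of $[s]$ independently with probability $p$, independently of $Y$. Chernoff's bound gives
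$$
\mathbb E D(T_\delta)\le\log K+e^{-\delta n/3}n\log q\le\log K+1.\tag{3}
$$
By the chain rule for relative entropy,
$$
\frac d{dp}\mathbb E D(T_p)=\sum_i\Delta_i,\qquad
\Delta_i=\mathrm{KL}(Y_i\|X_i)+\mathbb E_{T}\,I(Y_i;Y_T),
$$
where $T=T_p\setminus\{i\}$ and $I$ is mutual information.

Let $P$ be the orthogonal projection whose kernel is the direction of $W$, and put $Z=Y-\mathbb EY$. Then $PZ=0$, $\operatorname{tr}P=c$ and $|Z_i|\le1$. We claim that, for $0<p<1$,
$$
\Delta_i\ge pP_{ii}/(16q^2).\tag{4}
$$
We use Pinsker's inequality in the form $\mathrm{KL}(\mu\|\nu)\ge2(\int g\,d\mu-\int g\,d\nu)^2$ for $0\le g\le1$. Put $v=\mathbb EZ_i^2$.

Suppose first that $v<1/(4q)$. Take $g(y)=(y-\mathbb EY_i)^2$. Then $\mathbb Eg(X_i)\ge(g(0)+g(1))/q\ge1/(2q)$. So $\mathrm{KL}(Y_i\|X_i)\ge1/(8q^2)$, which implies (4).

Now suppose that $v\ge1/(4q)$; we may assume $P_{ii}>0$. Put $\zeta=-\sum_{j\in T}P_{ij}Z_j$. Since $PZ=0$,
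$$
\mathbb E[\zeta\mid Y]=pP_{ii}Z_i,\qquad
\operatorname{Var}(\zeta\mid Y)\le p\sum_jP_{ij}^2=pP_{ii}.
$$
Thus $\mathbb E[Z_i\zeta]=pP_{ii}v$ and $\mathbb E\zeta^2\le2pP_{ii}$. The variable $\zeta$ is a function of $(T,Y_T)$. Pinsker's inequality and Cauchy–Schwarz therefore give
$$
\Delta_i\ge2\,\mathbb E\big[\mathbb E[Z_i\mid T,Y_T]^2\big]
\ge\frac{2(\mathbb E[Z_i\zeta])^2}{\mathbb E\zeta^2}\ge pP_{ii}v^2.
$$
This proves (4).

Summing (4) over $i$ and integrating over $p\in(0,\delta)$ gives $\mathbb ED(T_\delta)\ge\delta^2c/(32q^2)$. Compare this with (3). ∎

### Counting almost periods

Let $f$ be a finitely supported probability mass function on a real vector space. Write
$$
\|f\|^2=\sum_af(a)^2,\qquad r_f(v)=\|f\|^{-2}\sum_af(a)f(a+v)\in[0,1].
$$
Any finitely generated additive subgroup containing $\operatorname{supp}f$ is torsion-free, so it can be identified with some $\mathbb Z^N$. On $\mathbb T^N=(\mathbb R/\mathbb Z)^N$, define the probability measure $d\nu=\|f\|^{-2}|\hat f(\theta)|^2d\theta$. Then
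$$
r_f(v)=\int\cos(2\pi\theta\cdot v)\,d\nu(\theta)\qquad(v\in\mathbb Z^N).\tag{5}
$$

**Lemma 3.3.** *Let $m\ge4$ be an integer, let $\eta=1/(25m^2)$, and put $B(f)=\{v:r_f(v)\ge1-\eta\}$. If $B(f)$ contains $d\ge1$ linearly independent vectors, then*
$$
|B(f)|\le8\,(4/m)^{d/2}\,\|f\|^{-2}.
$$

*Proof.* The set $B=B(f)$ lies in $\operatorname{supp}f-\operatorname{supp}f$, so it is a finite subset of $\mathbb Z^N$. Let $v_1,\dots,v_d\in B$ be linearly independent. Write $\|x\|_{\mathbb T}$ for the distance from $x$ to $\mathbb Z$, so that
$$8\|x\|_{\mathbb T}^2\le1-\cos2\pi x\le20\|x\|_{\mathbb T}^2.$$
By (5), $\int\|\theta\cdot v\|_{\mathbb T}^2\,d\nu\le\eta/8$ for all $v\in B$. By Markov's inequality, the compact set
$$
\Theta=\Big\{\theta:\ \frac1{|B|}\sum_{v\in B}\|\theta\cdot v\|_{\mathbb T}^2\le\frac\eta2,\quad
\frac1d\sum_{i=1}^d\|\theta\cdot v_i\|_{\mathbb T}^2\le\frac\eta2\Big\}
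$$
has $\nu(\Theta)\ge1/2$. Since $|\hat f|\le1$, its Haar measure satisfies $|\Theta|\ge\|f\|^2/2$.

Let $\Theta_m$ be the $m$-fold sumset of $\Theta$. For $\theta\in\Theta_m$, the triangle inequality gives $|B|^{-1}\sum_{v\in B}\|\theta\cdot v\|_{\mathbb T}^2\le1/50$. Hence $|B|^{-1}\sum_{v\in B}\cos(2\pi\theta\cdot v)\ge1/2$ on $\Theta_m$, and Parseval's identity yields
$$
|\Theta_m|\le4/|B|.\tag{6}
$$

Each $\theta\in\Theta$ satisfies $\|\theta\cdot v_i\|_{\mathbb T}\le1/(5m)$ for at least $d/2$ indices $i$. So there is $J\subseteq[d]$ with $|J|\ge d/2$ such that
$$
\Theta'=\{\theta\in\Theta:\|\theta\cdot v_i\|_{\mathbb T}\le1/(5m)\text{ for all }i\in J\}
$$
has measure at least $2^{-d}|\Theta|$.

By linear independence, the homomorphism $\theta\mapsto(\theta\cdot v_i)_{i\in J}$ maps $\mathbb T^N$ onto $\mathbb T^J$. Give each fibre the translate of the Haar probability measure of the kernel. Let $g(z)$ and $g_m(z)$ be the measures of $\Theta'$ and $\Theta_m$ in the fibre over $z$.

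If $\theta_0\in\Theta'$ lies over $z$, then translation by $(m-1)\theta_0$ sends the part of $\Theta'$ over $z$ into the part of $\Theta_m$ over $mz$. Thus $g_m(mz)\ge g(z)$. The function $g$ is supported on a box on which $z\mapsto mz$ is injective, with Jacobian $m^{|J|}$. Therefore
$$
|\Theta_m|=\int g_m\ge m^{|J|}\int g=m^{|J|}|\Theta'|\ge m^{d/2}2^{-d}\|f\|^2/2.
$$
Together with (6), this proves the lemma. ∎

## 4. Small corank

Fix $0<\delta<1/10$. In this section, implicit constants depend only on $b,q,\delta$.

Call a subspace $V\subseteq\mathbb R^n$ of codimension $k\ge1$ *spread* if, for every $T\subseteq[n]$ with $|T|\le\delta n$, the images of the vectors $e_i$, $i\notin T$, span a subspace of $\mathbb R^n/V$ of dimension at least $\delta k$.

**Proposition 4.1.** *For every $M>0$ there is $\alpha=\alpha(b,q,\delta,M)>0$ such that the following holds. Let $1\le k\le\alpha n$, let $X$ be admissible in $\mathbb R^n$, and let $b^{(1-4\delta)n}\le\sigma\le1$. Then there is a finite family $\mathcal U$ of subspaces with*
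$$
\sum_{U\in\mathcal U}\sigma^{\dim U}\le e^{-Mnk},
$$
*such that every spread subspace $V$ of codimension $k$ with $\max_a\mathbb P(X\in a+V)\ge\sigma$ contains a member of $\mathcal U$.*

*Proof.* Call $\sum_U\sigma^{\dim U}$ the *weight* of a family. We choose constants in the following order:

- a large $\lambda\ge1$;
- a much larger $\lambda'$;
- an integer $m$ with $(m/4)^{\delta/4}\ge e^{2\lambda'}$;
- a small $\alpha>0$.

Since $n\ge1/\alpha$, we may assume that $n$ is large. Put
$$
K=e^{\lambda k},\qquad L=e^{\lambda'k},\qquad\eta=\frac1{25m^2},\qquad\beta=\frac{1-b}2.
$$

We assign to each $V$ as in the statement a subspace of $V$, and then bound the weight of the family of all assigned subspaces. For $S\subseteq[n]$, let
$$Q(S)=\max_a\mathbb P(X_S\in a+V).$$
Conditioning on the coordinates outside $S$ shows that $Q(S)\ge Q([n])\ge\sigma$.

### Case 1: $Q(S)>K\sigma$ for some $S$ with $|S|\ge(1-3\delta)n$

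Apply Lemma 3.1 to the law of $X_S$. Some translate of $V$ contains a stable flat $W\subseteq\mathbb R^S$ of mass at least $K\sigma/e\ge\sigma$. Assign to $V$ the direction of $W$.

Let $u=\dim W$. Lemma 2.1 gives $b^{|S|-u}\ge\sigma\ge b^{(1-4\delta)n}$, so $u\ge\delta n$. By Lemma 3.1 and the bound $\sigma^{-1}\le b^{-n}$, the subspaces assigned in this case have total weight at most
$$
2^n\sum_{\delta n\le u\le n}e^{2n}\Big(\frac e{K\sigma}\Big)^{u+1}\sigma^u\le e^{O(n)-\delta\lambda nk}.
$$
Fix $\lambda$ so that this is at most $\frac12e^{-Mnk}$.

### Case 2: $Q(S)\le K\sigma$ whenever $|S|\ge(1-3\delta)n$

**Step 1: ordering the coordinates.** Let $\ell=\lceil\delta k\rceil\le k$. Since $V$ is spread, we can greedily choose $\lfloor\delta n/\ell\rfloor$ disjoint *blocks* of $\ell$ coordinates, so that the vectors $e_i$ in each block are linearly independent modulo $V$. Their union $T_0$ satisfies $\delta n/2\le|T_0|\le\delta n$. Choose a set $T_1$ of $\lfloor\delta n\rfloor$ further coordinates.

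List the coordinates outside $T_0\cup T_1$ first, then those in $T_0$, then those in $T_1$, keeping the original order within each part. After this relabelling,
$$
T_0=\{s_0+1,\dots,s\},\qquad T_1=\{s+1,\dots,n\},
$$
with $s_0\ge(1-2\delta)n$ and $s\ge(1-\delta)n$. We keep the pair $(T_0,T_1)$ fixed until Step 6.

**Step 2: a chain of subspaces.** For $t\le n$, define
$$
D_t=\operatorname{supp}X_{[t]}-\operatorname{supp}X_{[t]},\qquad
U_t=\operatorname{span}(V\cap D_t)\subseteq\mathbb R^t.
$$
Then $|D_t|\le q^{2n}$ and $0\in D_{t-1}\subseteq D_t$. Hence $U_{t-1}\subseteq U_t\subseteq V$. We assign $U_n$ to $V$.

Let $f_t$ be the law of the image of $X_{[t]}$ in $G_t=\mathbb R^t/U_t$. It is important that **$f_t$ is determined by $U_t$, without further knowledge of $V$.**

Two support points of $X_{[t]}$ are congruent modulo $U_t$ exactly when they are congruent modulo $V$. So, if $X'$ is an independent copy of $X$,
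$$
\mathcal E_t:=\|f_t\|^2=\mathbb P(X_{[t]}-X'_{[t]}\in V).
$$
Modulo $V$, the law of $X_{[t]}$ is an average of translates of the law of $X_{[t-1]}$. Hence $\mathcal E_t$ is nonincreasing, and
$$
\mathcal E_t\le\mathcal E_{s_0}\le Q([s_0])\le K\sigma\qquad(t\ge s_0).\tag{7}
$$

**Step 3: the start of the chain.** Since $Q([s])\ge\sigma$, some translate of $V$ contains a flat $W\subseteq\mathbb R^s$ that is stable for the law of $X_{[s]}$ and has mass at least $\sigma/e$. This flat is the affine hull of its support points, so its direction $U_*$ is contained in $U_s$.

If $T\subseteq[s]$ and $|T|\le2\delta n$, then
$$
\mathbb P(X_{[s]}\in W\mid X_T=x_T)\le Q([s]\setminus T)\le K\sigma\le eK\,\mathbb P(X_{[s]}\in W).
$$
Lemma 3.2 gives
$$
s-\dim U_s\le s-\dim U_*\le\kappa:=\lfloor32q^2\delta^{-2}(2+\lambda k)\rfloor=O(\lambda k).\tag{8}
$$
Thus $U_s$ is spanned by $U_*$ and $\kappa$ vectors of $D_s$, some possibly zero. By Lemma 3.1, the family of possible spaces $U_s$ has weight at most
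$$
q^{2n\kappa}\sum_{u=0}^ne^{2n}(e/\sigma)^{u+1}\sigma^u\le e^{O(\lambda nk)}.\tag{9}
$$

**Step 4: nearly all later steps add one dimension.** Choose $a$ with $\mathbb P(X\in a+V)\ge\sigma$. By averaging, we can choose support values $x_n,x_{n-1},\dots,x_1$ in turn so that the numbers
$$
p_t=\mathbb P(X\in a+V\mid X_i=x_i\text{ for all }i>t)
$$
satisfy $p_{t-1}\ge p_t$. Since $p_0>0$, we have $x\in a+V$. It follows that $p_t=\mathbb P(X_{[t]}-x_{[t]}\in V)$, and
$$\sigma\le p_n\le\dots\le p_s\le K\sigma.$$
Call $t\in T_1$ *steep* if $p_t<(b+\beta)p_{t-1}$. Since $b+\beta<1$, there are $O(\lambda k)$ steep indices.

Suppose $t\in T_1$ is not steep. Expand $p_t$ according to the value of $X_t$. The value $x_t$ contributes at most $bp_{t-1}$. So some $y\in\operatorname{supp}X_t\setminus\{x_t\}$ satisfies
$$
\mathbb P\big(X_{[t-1]}-x_{[t-1]}+(y-x_t)e_t\in V\big)\ge\beta p_{t-1}\ge\beta\sigma.
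$$
The values $z$ of $X_{[t-1]}$ for which this event occurs are congruent to each other modulo $V$. They therefore have a common image $\bar z\in G_{t-1}$, and
$$
\bar z\in H_{t-1}:=\{v\in G_{t-1}:f_{t-1}(v)\ge\beta\sigma\}.
$$
For any such $z$, the vector
$$
z-x_{[t-1]}+(y-x_t)e_t\tag{10}
$$
lies in $V\cap D_t\subseteq U_t$ but not in $\mathbb R^{t-1}$.

Put $d_t=\dim U_t-\dim U_{t-1}\ge0$. We have shown that $d_t\ge1$ unless $t$ is steep. Call $t\in T_1$ *regular* if it is not steep and $d_t=1$.

By (8), $\sum_{t\in T_1}(d_t-1)\le\kappa$. The only negative terms equal $-1$ and occur at steep indices. Consequently
$$
\#\{t\text{ irregular}\}=O(\lambda k),\qquad\sum_{t\text{ irregular}}d_t=O(\lambda k).\tag{11}
$$

For regular $t$, the space $U_t$ is spanned by $U_{t-1}$ and the vector (10). Thus, given $x$ and $U_{t-1}$, it is determined by the pair $(y,\bar z)$. There are at most $q$ choices of $y$, and
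$$
|H_{t-1}|\le\min\Big\{\frac1{\beta\sigma},\ \frac{\mathcal E_{t-1}}{\beta^2\sigma^2}\Big\}.\tag{12}
$$

**Step 5: most regular steps have few outcomes.** Divide the regular indices into three types.

- Type I: $\mathcal E_{t-1}\le\sigma/L$.
- Type II: $\mathcal E_{t-1}>\sigma/L$ and $\mathcal E_t\ge(1-\eta/q^2)\mathcal E_{t-1}$.
- Type III: all other regular indices.

By (7) and monotonicity, at most $1+q^2\eta^{-1}\log(KL)$ indices have type III. Now $\log(KL)\le(\lambda+\lambda')\alpha n$. In view of (11), if $\alpha$ is small enough then
$$
\text{at least }\delta n/2\text{ indices have type I or II.}\tag{13}
$$

For type I, (12) leaves at most $1/(\beta^2L\sigma)$ choices of $\bar z$. For type II, let $w\in G_{t-1}$ be the image of $x_{[t-1]}-z$. We claim that
$$
w\in B(f_{t-1})\qquad\text{and}\qquad|B(f_{t-1})|\le\frac8{L\sigma}.\tag{14}
$$
Write $r=r_{f_{t-1}}$.

By regularity, the natural map $G_{t-1}\to G_t$ is an isomorphism. By (10), it identifies $w$ with the image of $(y-x_t)e_t$. Since $\mathbb P(X_t=y,\,X_t'=x_t)\ge q^{-2}$,
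$$
1-\frac\eta{q^2}\le\frac{\mathcal E_t}{\mathcal E_{t-1}}
=\mathbb E\,r\Big(\frac{X_t-X_t'}{y-x_t}\,w\Big)\le1-\frac{1-r(w)}{q^2}.
$$
This proves the first assertion of (14).

For the second, we find many independent vectors in $B(f_{t-1})$. For each $i\in T_0$, choose distinct support values $y_i,y_i'$ of $X_i$, and let $v_i\in G_{t-1}$ be the image of $(y_i-y_i')e_i$.

Apply (5) in the group generated by the images of all possible values of $X_ie_i$, $i<t$. Let $\phi_i$ be the Fourier transform of the law of the image of $X_ie_i$. Then $\hat f_{t-1}=\prod_{i<t}\phi_i$. For $i\in T_0$,
$$
|\phi_i(\theta)|^2\le1-q^{-2}(1-\cos2\pi\theta\cdot v_i)\le\exp\big(-q^{-2}(1-\cos2\pi\theta\cdot v_i)\big).
$$
Since $D_{s_0}\subseteq D_{t-1}$, Parseval's identity gives $\int\prod_{i\le s_0}|\phi_i|^2d\theta=\mathcal E_{s_0}$. Hence
$$
\int\exp\Big(q^{-2}\sum_{i\in T_0}(1-\cos2\pi\theta\cdot v_i)\Big)d\nu\le\frac{\mathcal E_{s_0}}{\mathcal E_{t-1}}\le KL.
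$$
Jensen's inequality and (5) now yield
$$\sum_{i\in T_0}(1-r(v_i))\le q^2\log(KL).$$

So $v_i\notin B(f_{t-1})$ for at most $q^2\eta^{-1}\log(KL)$ indices $i\in T_0$. For small $\alpha$, this number is at most $|T_0|/2$. In some block, therefore, at least half of the vectors $v_i$ lie in $B(f_{t-1})$. These vectors are linearly independent because $U_{t-1}\subseteq V$, and there are at least $\delta k/2$ of them. Lemma 3.3 and the choice of $m$ give
$$
|B(f_{t-1})|\le\frac{8(4/m)^{\delta k/4}}{\mathcal E_{t-1}}\le8L^{-2}\cdot\frac L\sigma.
$$
This proves (14).

**Step 6: the count.** Let the *record* of $V$ consist of:

- the pair $(T_0,T_1)$;
- the point $x$;
- the label (irregular, I, II or III) of each $t\in T_1$;
- the sequence $(d_t)_{t\in T_1}$.

Since $\sum d_t\le n$, there are at most $3^nq^n4^n4^n=e^{O(n)}$ records.

Fix a record and a space $U_{t-1}$ that occurs with it. The sets $H_{t-1}$ and $B(f_{t-1})$ are then fixed, and $w$ determines $\bar z$. At an irregular index, $U_t$ is spanned by $U_{t-1}$ and $d_t$ vectors of $D_t$. By (12) and (14), the number of possible $U_t$, multiplied by $\sigma^{d_t}$, is therefore at most
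$$
\begin{cases}
q^{2nd_t}&\text{if }t\text{ is irregular},\\
q/(\beta^2L)&\text{for type I},\\
8q/L&\text{for type II},\\
q/\beta&\text{for type III}.
\end{cases}
$$
Multiply these bounds along the chain and sum over the records. By (9), (11) and (13), the possible spaces $U_n$ have total weight at most
$$
e^{O(\lambda nk)}L^{-\delta n/2}=\exp\big(O(\lambda nk)-\delta\lambda'nk/2\big).
$$
The implicit constant does not depend on $\lambda'$ or $m$. Choose $\lambda'$ so that this bound is at most $\frac12e^{-Mnk}$. Together with Case 1, this proves the proposition. ∎

**Theorem 4.2.** *For every $M>0$ there is $\alpha=\alpha(b,q,\delta,M)>0$ such that the following holds. Let $n'\in\{n-1,n\}$, let $V=\operatorname{span}(R_1,\dots,R_{n'})$, and let $1\le k\le\alpha n$. Then*
$$
\mathbb P\big(\operatorname{codim}V=k,\ V\text{ is spread},\ \rho(V)\ge b^{(1-4\delta)n}\big)\le e^{-Mnk},\tag{15}
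$$
$$
\mathbb P\big(\operatorname{codim}V=k,\ V\text{ is not spread}\big)\le n^ke^{\operatorname{Ent}(\delta)n}\,b^{(1-3\delta)nk},\tag{16}
$$
*where $\operatorname{Ent}(\delta)=-\delta\log\delta-(1-\delta)\log(1-\delta)$.*

*Proof.* On the event in (15), we have $\sigma\le\rho(V)<2\sigma$ for one of the $O(n)$ numbers $\sigma=2^ib^{(1-4\delta)n}\le1$, $i\ge0$. The maximum defining $\rho(V)$ is attained at some $j\in[n]$.

Fix $\sigma$ and $j$, and apply Proposition 4.1 to the law of $R_j$, with a parameter $M'$. Then $V$ contains some $U\in\mathcal U$. Lemma 2.2 with $h=\dim U$ gives
$$
\mathbb P(U\subseteq V,\ \rho(V)\le2\sigma)\le4^n\sigma^{\dim U}.
$$
Summing over $U$, $\sigma$ and $j$ gives $e^{O(n)-M'nk}$. This proves (15) if $M'$ is large enough.

Now suppose $V$ has codimension $k$ and is not spread. Then $V+\mathbb R^{[n]\setminus T}$ has codimension greater than $(1-\delta)k$ for some $T$ with $|T|\le\delta n$. So $V^\perp\cap\mathbb R^T$ has dimension at least $h=\lceil(1-\delta)k\rceil$.

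The space $V^\perp$ is the kernel of the matrix with rows $R_1,\dots,R_{n'}$. Hence some $h$ columns of this matrix lie in the span of at most $\delta n$ other columns. There are at most $n^ke^{\operatorname{Ent}(\delta)n}$ choices of the two sets of columns. For each choice, Lemma 2.1 bounds the probability by $b^{(n'-\delta n)h}\le b^{(1-3\delta)nk}$. ∎

## 5. Sublattices of small determinant

In this section all constants are absolute and $N\ge2$. A *lattice* is a discrete subgroup of $\mathbb R^N$, of any rank. Its determinant is its covolume in its span, with $\det\{0\}=1$. Its dual $\Lambda^*$ is taken inside its span. A sublattice $\Gamma\subseteq\Lambda$ is *primitive* if $\Gamma=\Lambda\cap\operatorname{span}\Gamma$.

We use the following standard facts.

- A lattice has only finitely many sublattices with determinant below any given bound.
- If $\Gamma$ is primitive in $\Lambda$, the orthogonal projection of $\Lambda$ onto $\Gamma^\perp$ is a lattice of determinant $\det\Lambda/\det\Gamma$. Its dual is $\Lambda^*\cap\Gamma^\perp$.
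- If $\Lambda\subseteq\mathbb Z^N$, then $\Lambda\subseteq\Lambda^*$ and $|\Lambda^*/\Lambda|=(\det\Lambda)^2\ge1$. The orthogonal projection of $\mathbb Z^N$ onto $\operatorname{span}\Lambda$ lies in $\Lambda^*$.

**Theorem 5.1** (Regev and Stephens-Davidowitz [RS, Theorem 1.2]). *Let $\Lambda$ be a lattice of rank $d\ge1$, all of whose sublattices have determinant at least $1$. Then $\sum_{y\in\Lambda}e^{-\pi t^2\|y\|^2}\le3/2$, where $t=10(\log d+2)$.*

In particular, such a lattice in $\mathbb R^N$ has at most $2\exp(CR^2\log^2N)$ points of norm at most $R$.

For each lattice $\Lambda$ and each $\tau>0$, fix a sublattice $\Lambda[\tau]$ minimizing $\tau^{-\operatorname{rank}\Gamma}\det\Gamma$ over all sublattices $\Gamma\subseteq\Lambda$.

**Lemma 5.2.** *Let $E=\operatorname{span}\Lambda[\tau]$.*

*(a) $\det\Lambda[\tau]\le\tau^{\dim E}$.*

*(b) Every sublattice $\Gamma\subseteq\Lambda$ satisfies $\det\Gamma\ge\tau^{c}\det(\Gamma\cap E)$, where $c=\operatorname{rank}\Gamma-\operatorname{rank}(\Gamma\cap E)$.*

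*(c) The points of $\Lambda$ of norm at most $R$ lie in at most $2\exp(CR^2\tau^{-2}\log^2N)$ cosets of $E$.*

*(d) $\Lambda[\tau]^*$ has at most $2\exp(C\tau^2\log^2N)$ points of norm at most $1$.*

*Proof.* Comparing with the zero sublattice gives (a).

By minimality, $\Lambda[\tau]$ is primitive. Let $\bar\Lambda$ be the projection of $\Lambda$ onto $E^\perp$. The preimage in $\Lambda$ of a sublattice $\bar\Gamma\subseteq\bar\Lambda$ has determinant $\det\bar\Gamma\cdot\det\Lambda[\tau]$. Minimality therefore gives $\det\bar\Gamma\ge\tau^{\operatorname{rank}\bar\Gamma}$. Applying Theorem 5.1 to $\tau^{-1}\bar\Lambda$ proves (c).

For (b), the ratio $\det\Gamma/\det(\Gamma\cap E)$ is the determinant of the projection of $\Gamma$ onto $(\Gamma\cap E)^\perp$. Projecting further onto $E^\perp$ gives a sublattice of $\bar\Lambda$ of the same rank $c$, and does not increase the determinant.

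For (d), let $\Gamma$ be a primitive sublattice of $\Lambda[\tau]^*$ of rank $c$. Then $\Lambda[\tau]\cap\Gamma^\perp$ has rank $\dim E-c$ and determinant $\det\Gamma\cdot\det\Lambda[\tau]$. Minimality gives $\det\Gamma\ge\tau^{-c}$. The same bound follows for nonprimitive $\Gamma$. Apply Theorem 5.1 to $\tau\Lambda[\tau]^*$. ∎

For subspaces $E,F$, put
$$\partial(E,F)=\dim(E+F)-\min\{\dim E,\dim F\}.$$
This quantity does not increase when a linear map is applied to both spaces. Also, $\partial(\operatorname{im}P,\operatorname{im}P')\le\operatorname{rank}(P-P')$ for matrices $P,P'$ of the same size.

**Theorem 5.3.** *For $h\ge1$, there is a family $\mathcal F$ of at most $\exp(Ch^2N^2/\log N)$ subspaces of $\mathbb R^N$ with the following property. For every lattice $\Lambda\subseteq\mathbb Z^N$ with $\det\Lambda\le e^{hN}$, some $F\in\mathcal F$ satisfies*
$$\partial(\operatorname{span}\Lambda,F)\le ChN/\log N.$$

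*Proof.* Put
$$D=e^{2hN},\qquad s=N^{1/10},\qquad g=40hN/\log N,$$
so that $s^g=D^2$. Let $P$ be the orthogonal projection onto $\operatorname{span}\Lambda$. We will describe $P$, up to an error of rank at most $5g$, by data with few possible values.

Let $\Omega=\{a\in\mathbb Z^N:Pa\in\mathbb Z^N\}$. It contains the kernel of the map $\mathbb Z^N\to\Lambda^*/\Lambda$ induced by $P$. So for each $J\subseteq[N]$, the lattice $\Omega_J=\Omega\cap\mathbb Z^J$ has index at most $D$ in $\mathbb Z^J$.

**Step 1: a small set of coordinates.** Define
$$
\operatorname{cost}_J(\Gamma)=s^{|J|-\operatorname{rank}\Gamma}\det\Gamma,\qquad
\varphi(J)=\min_{\Gamma\subseteq\Omega_J}\operatorname{cost}_J(\Gamma).
$$
Then $\varphi(\varnothing)=1$ and $\varphi(J)\le\det\Omega_J\le D$. Start from $J=\varnothing$, and add an index whenever doing so multiplies $\varphi$ by more than $\sqrt s$. The process ends with $|J|\le g$ and
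$$
\varphi(J\cup\{j\})\le\sqrt s\,\varphi(J)\qquad(j\notin J).\tag{17}
$$
Let $\Delta=\Omega_J[s^2]$, let $E=\operatorname{span}\Delta\subseteq\mathbb R^J$, and let $P_E$ be the orthogonal projection onto $E$.

**Step 2: a relation for each other coordinate.** We claim that for each $j\notin J$ there are $m_j\in\mathbb Z$ and $a_j\in\mathbb Z^J$ with
$$
m_je_j-a_j\in\Omega,\qquad1\le m_j\le\sqrt s,\qquad\|a_j-P_Ea_j\|\le\sqrt s.\tag{18}
$$

Let $\Gamma'$ attain $\varphi(J\cup\{j\})$. If $\Gamma'\subseteq\mathbb Z^J$, its cost would be at least $s\varphi(J)$, contradicting (17). So
$$\Gamma'=\Gamma\oplus\mathbb Z(m_je_j-a_j),$$
where $\Gamma=\Gamma'\cap\mathbb Z^J$, $m_j\ge1$ and $a_j\in\mathbb Z^J$. Computing its determinant and using (17), we get
$$
\operatorname{cost}_J(\Gamma)\,\big(m_j^2+\operatorname{dist}(a_j,\operatorname{span}\Gamma)^2\big)^{1/2}\le\sqrt s\,\varphi(J).
$$
The first factor on the left is at least $\varphi(J)$, so $m_j$ and $\operatorname{dist}(a_j,\operatorname{span}\Gamma)$ are at most $\sqrt s$. The second factor is at least $1$, so $\operatorname{cost}_J(\Gamma)\le\sqrt s\,\varphi(J)$.

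Let $c=\operatorname{rank}\Gamma-\operatorname{rank}(\Gamma\cap E)$. Lemma 5.2(b), with $\tau=s^2$, gives
$$\operatorname{cost}_J(\Gamma)\ge s^c\operatorname{cost}_J(\Gamma\cap E)\ge s^c\varphi(J).$$
Hence $c=0$, so $\Gamma\subseteq E$. This proves (18).

**Step 3: specifying $PP_E$.** There are at most $2^N$ choices of $J$. Given $J$, there are at most $D^{2g}$ choices of $\Omega_J$. Indeed, its Hermite normal form has at most $D^{|J|}$ possible diagonals, and each diagonal has at most $D^{|J|}$ completions. These data determine $\Delta$ and $E$.

The $i$th row of $PP_E$ is the vector $P_EPe_i\in E$, which has norm at most $1$. For $a\in\Delta$,
$$\langle P_EPe_i,a\rangle=\langle e_i,Pa\rangle\in\mathbb Z.$$
So every row lies in $\Delta^*$. By Lemma 5.2(d), there are at most $\exp(O(Ns^4\log^2N))$ choices of $PP_E$.

**Step 4: specifying the remaining columns.** The data so far determine
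$$\Sigma=\mathbb Z^N+PP_E\mathbb Z^J.$$
We have $P_E\mathbb Z^J\subseteq\Delta^*$ and $P\Delta\subseteq\mathbb Z^N$. Thus, by Lemma 5.2(a),
$$
[\Sigma:\mathbb Z^N]\le|\Delta^*/\Delta|=(\det\Delta)^2\le s^{4g}.
$$
In particular, $\Sigma$ is a lattice. Intersecting with $\mathbb Z^N$ shows that each of its sublattices has determinant at least $s^{-4g}$. By Lemma 5.2(a), the space $E'=\operatorname{span}\Sigma[1/s]$ therefore has dimension at most $4g$.

For $j\notin J$, put
$$
u_j=P(m_je_j-a_j)+PP_Ea_j=m_jPe_j-P(a_j-P_Ea_j).
$$
By (18), the first expression shows that $u_j\in\Sigma$, and the second shows that $\|u_j\|\le2\sqrt s$. By Lemma 5.2(c), the pair $(m_j,\,u_j+E')$ has at most $\exp(O(s^3\log^2N))$ possible values. Specify this pair for each $j\notin J$.

Let $u_j'$ be the projection of $u_j$ onto $(E')^\perp$. Let $P'$ have $j$th column $u_j'/m_j$ for $j\notin J$, and zero for $j\in J$. The data determine $P'$. Every column of $P-P'$ lies in $P\mathbb R^J+E'$, so $\operatorname{rank}(P-P')\le5g$.

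Let $\mathcal F$ consist of the images of all possible matrices $P'$. Then
$$
|\mathcal F|\le2^ND^{2g}\exp\big(O(N^{1.4}\log^2N)\big)\le\exp\big(O(h^2N^2/\log N)\big).\qquad∎
$$

## 6. Large corank

In this section constants depend only on $b$ and $q$, and $n$ is large. Define $\psi(W)$ by
$$\rho(W)=b^{\,n-\psi(W)}.$$
The function $\psi$ is increasing, takes finitely many values, and satisfies $|\psi|=O(n)$.

**Lemma 6.1.** *Let $\gamma=C_1\log\log n/\log n$, where $C_1$ is a sufficiently large constant. There is a family $\mathcal U$ of subspaces of $\mathbb R^n$ with*
$$\log|\mathcal U|=O\big(n^2(\log\log n)^2/\log n\big),$$
*such that for every subspace $W\subseteq\mathbb R^n$ some $U\in\mathcal U$ satisfies*
$$
\dim(W+U)\le\dim W+\gamma n,\qquad\psi(W)\le\dim U+2\gamma n.
$$

*Proof.* Put $N=qn$. Let $\chi\in\{0,1\}^N$ consist of $n$ independent, uniformly chosen standard basis vectors of $\mathbb R^q$. By admissibility, for each $j$ there is a linear map $\pi_j:\mathbb R^N\to\mathbb R^n$ such that $\pi_j\chi$ has the law of $R_j$.

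Take $\mathcal F$ from Theorem 5.3 with $h=2\log\log N$, and put
$$\mathcal U=\{\pi_jF:j\in[n],\ F\in\mathcal F\}.$$

Given $W$, choose $j$ and $a$ with $\mathbb P(\pi_j\chi\in a+W)=\rho(W)$. Define
$$
\Lambda=\mathbb Z^N\cap\pi_j^{-1}W,\qquad E=\operatorname{span}\Lambda[\log^2N],\qquad W_0=\pi_jE\subseteq W.
$$
Any two values of $\chi$ that map into $a+W$ differ by a vector of $\Lambda$ of norm at most $\sqrt{2n}$. By Lemma 5.2(c), these values lie in at most $\exp(O(n/\log^2n))$ cosets of $E$. Their images lie in at most that many cosets of $W_0$. Lemma 2.1 gives
$$
\psi(W)\le\dim W_0+O(n/\log^2n).
$$

By Lemma 5.2(a), $\det\Lambda[\log^2N]\le e^{hN}$. So some $F\in\mathcal F$ has $\partial(E,F)\le\gamma n$. Then $U=\pi_jF$ satisfies $\partial(W_0,U)\le\gamma n$, and both conclusions follow. ∎

**Theorem 6.2.** *Uniformly for $1\le k\le n$,*
$$
\mathbb P(\operatorname{rank}A\le n-k)\le b^{nk}\exp\Big(O\Big(n^2\sqrt{\tfrac{\log\log n}{\log n}}\Big)\Big).
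$$

*Proof.* Let $V$ be the row space, and suppose $\dim V\le n-k$. Choose a subspace $W\supseteq V$ maximizing
$$\psi(W)-\gamma^{-1/2}\dim W.$$
Comparing $W$ with $V$ gives $\dim W\le\dim V+O(\sqrt\gamma\,n)$.

Take $U\in\mathcal U$ for this $W$ from Lemma 6.1, and put $d=\dim U$. Comparing $W$ with $W+U$ gives
$$
\psi(V+U)\le\psi(W+U)\le\psi(W)+\sqrt\gamma\,n\le d+2\gamma n+\sqrt\gamma\,n.
$$
Also, $\dim(V+U)\le\dim W+\gamma n$. So there is a deterministic positive integer $r=O(\sqrt\gamma\,n)$ such that
$$
\dim(V+U)\le n-k+r,\qquad\rho(V+U)\le b^{\,n-d-r}.\tag{19}
$$

If $k<3r$, the theorem is trivial. Otherwise, fix $U\in\mathcal U$, of dimension $d$. The event (19) is empty unless $d\le n-k+r$. In that case Lemma 2.2, with $h=k+d-r$, bounds its probability by $2^nb^{(n-d-r)(k+d-r)}$. Finally,
$$
(n-d-r)(k+d-r)=nk+d(n-k-d)-r(n+k)+r^2\ge nk-3rn.
$$
Summing over $U$ gives the bound $|\mathcal U|\,2^nb^{nk-3rn}$, which proves the theorem. ∎

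## 7. Proof of Theorem 1.1

We may assume that $A$ is admissible and that $b+\varepsilon<1$. Choose $\delta\in(0,1/10)$ so small that
$$e^{\operatorname{Ent}(\delta)}b^{1-4\delta}\le b+\varepsilon/4.$$
Take $\alpha$ from Theorem 4.2 with $M=\log(1/b)$. Let $V$ be the row space of $A$.

Suppose $1\le k\le\alpha n$. Lemma 2.2, with $U=\{0\}$ and $h=k$, gives
$$
\mathbb P\big(\operatorname{codim}V=k,\ \rho(V)\le b^{(1-4\delta)n}\big)\le n^kb^{(1-4\delta)nk}.
$$
Adding (15) and (16), we obtain, for large $n$,
$$
\mathbb P(\operatorname{rank}A=n-k)\le3n^k(b+\varepsilon/4)^{nk}\le(b+\varepsilon/2)^{nk}.
$$
For $k>\alpha n$, the same final bound follows from Theorem 6.2, whose error factor is then $e^{o(nk)}$. Summing over all coranks at least $k$ gives
$$
\mathbb P(\operatorname{rank}A\le n-k)\le n(b+\varepsilon/2)^{nk}\le(b+\varepsilon)^{nk}.
$$

For the determinant, let $V'$ be the span of the first $n-1$ rows. If $\operatorname{codim}V'\ge2$, then $A$ is singular, which has probability at most $n(b+\varepsilon/2)^n$.

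If $\operatorname{codim}V'=1$, condition on the first $n-1$ rows. Then $\det A$ is a nonzero linear function of $R_n$ with kernel $V'$. It equals a given $z$ with conditional probability at most $\rho(V')$. By Theorem 4.2 with $n'=n-1$ and $k=1$,
$$
\mathbb P(\det A=z)\le n(b+\varepsilon/2)^n+b^{(1-4\delta)n}+b^n+ne^{\operatorname{Ent}(\delta)n}b^{(1-3\delta)n}.
$$
For large $n$, this is at most $(b+\varepsilon)^n$. All thresholds on $n$ depend only on $b$, $q$ and $\varepsilon$, so the reduction in Section 2 completes the proof. ∎
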